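\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\MM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[An integral test for Besicovitch sets]{An integral test for the generalized Hausdorff dimension of Besicovitch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all gauge functions $h$ for which every Besicovitch set in $\R^2$ has positive Hausdorff $h$-measure. When $h(r)/r^2$ is nonincreasing, the condition is $\int_0 r\,dr/h(r)<\infty$. In particular, a Besicovitch set can have measure zero for $r^2\log(1/r)\log\log(1/r)$. This settles a problem left open by Keich. We also determine all gauges for which some Besicovitch set has positive and finite measure; $r^2\log(1/r)$ is one of them. Finally, we answer two questions of Chen, Yan and Zhong about the sets they constructed.
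\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{Besicovitch set} we mean a compact Lebesgue null subset of $\R^2$ containing unit segments in all directions. Such sets go back to Besicovitch \cite{Bes}. Among the later constructions are the trees of Perron \cite{Per} and Schoenberg \cite{Sch}, the series of Sawyer \cite{Saw} and Bishop \cite{Bis}, and the random sets of Alexander \cite{Ale} and Babichenko et al.\ \cite{BPPSW}. See Wolff \cite{Wol} for background.

Davies \cite{Dav} proved that Besicovitch sets have Hausdorff dimension 2, and one may ask more precisely for which gauges $h$ the Hausdorff measure $\HH^h$ is positive on all of them. Keich \cite{Kei}, building on C\'ordoba \cite{Cor} and Bourgain \cite{Bou}, proved positivity for $r^2\log(1/r)(\log\log(1/r))^{2+\eta}$, $\eta>0$. He also gave an example of finite measure for $r^2\log(1/r)$. The gap between the two gauges remained (see \cite[\S\,2.2]{Rel}), as did the question whether the measure can vanish for $r^2\log(1/r)$. Chen, Yan and Zhong \cite{CYZ} studied a family of iterated Perron trees $E_{\{M_n\}}$. Their main theorem gives a member of this family whose measure is finite for $r^2\log(1/r)$ and infinite for $r^2\log(1/r)(\log\log(1/r))^\eta$, for every $\eta>0$.

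In this paper we solve the problem for all gauges. A \emph{gauge} is a nondecreasing function $h:(0,1]\to(0,\infty)$ with $h(0+)=0$; explicit formulas are meant for small $r$. Put
\begin{equation}\label{eq:I}
\varphi(r)=\inf_{0<s\le r}\frac{h(s)}{s^2},\qquad \II(h)=\int_0^1\frac{dr}{r\varphi(r)},
\end{equation}
with $1/0=\infty$. If $h(r)/r^2$ is nonincreasing, then $\II(h)=\int_0^1 r\,dr/h(r)$.

\medskip
\noindent\textbf{Theorem A}. \textit{Let $h$ be a gauge.}

\noindent(i) \textit{If $\II(h)<\infty$, then every Besicovitch set has non-$\sigma$-finite $\HH^h$-measure.}

\noindent(ii) \textit{If $\II(h)=\infty$, then there is a Besicovitch set $E$ with $\HH^h(E)=0$.}
\medskip

Thus all Besicovitch sets have positive measure for
\[
r^2\log(1/r)(\log\log(1/r))^{\gamma}
\]
if and only if $\gamma>1$. The iterated logarithm in Keich's bound is necessary, and its critical exponent is 1. Moreover, there is no gauge for which all Besicovitch sets have positive measure and one of them has finite measure.

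Individual sets can nevertheless have an exact gauge, and we determine which gauges occur.

\medskip
\noindent\textbf{Theorem B}. \textit{Let $h$ be a gauge. There is a Besicovitch set $E$ with $0<\HH^h(E)<\infty$ if and only if $\II(h)=\infty$ and $h(r)/r^2\to\infty$ as $r\to0$.}
\medskip

We prove a stronger, homogeneous statement (Theorem \ref{thm:exact}). The set $E$ is a union of segments, and $\HH^h$ on $E$ is comparable to the product of the measure on directions and the length along the segments. For $h(r)=r^2\log(1/r)$ this replaces the two gauges in the main theorem of \cite{CYZ} by a single one.

At the end of \cite[\S\,5]{CYZ} it is asked whether $E_{\{M_n\}}$ has positive measure for $r^2\log(1/r)$ when $M_n$ grows fast enough, and whether it has measure zero when $M_n=2^n$. The answers are no and yes, respectively.

\medskip
\noindent\textbf{Theorem C}. \textit{Let $h(r)=r^2\log(1/r)$. Then $\HH^h(E_{\{M_n\}})=0$ for every strictly increasing sequence $\{M_n\}$ of powers of $2$.}
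\medskip

Our examples are also minimal, much as those of \cite{CYZ} are. For related properties of typical Besicovitch sets see K\"orner \cite{Kor}.

\medskip
\noindent\textbf{Theorem D}. \textit{The sets $E$ in Theorems A\,\emph{(ii)} and B can be chosen so that in each direction at most two lines meet $E$ in positive length, and exactly one does outside a countable set of directions.}
\medskip

Part (i) of Theorem A follows the maximal function argument of Bourgain and Keich, with the scales grouped in doubly exponential blocks. For part (ii) we use the lines
\begin{equation}\label{eq:series}
y=\sum_{k\ge1}\e_k2^{-k}(x-t_k),\qquad \e_k\in\{0,1\}.
\end{equation}
These are not new. Equally spaced $t_k$ give the trees used in \cite{Sch,Kei,CYZ}, and slowly moving dense sequences appear in \cite{Saw,Bis}. Our point is the choice of speed. If $t_k$ moves by $\Delta_k$ at step $k$, then the part of the set over that step can be covered at a cost of roughly $\Delta_k^2\varphi(2^{-k})$. When $\II(h)=\infty$, these costs can be made summable while $t_k$ crosses $[0,1]$ infinitely often.

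The same construction works in $\R^d$ and gives measure zero for the gauge $r^d(\log(1/r)\log\log(1/r))^{d-1}$. For comparison, the neighborhood estimates of Fern\'andez-Delgado and de la Salle \cite{FdS} and Altaf \cite{Alt} give finite measure for $r^d(\log(1/r))^{d-1}$. We do not prove a matching lower bound when $d\ge3$.

Theorem B needs a different construction. As the proof of Theorem C shows, a steady motion of $t_k$ produces rare points of excessive density. We therefore let $t_k$ pause at a sequence of sites. Each pause creates exactly the required density over a short window, and small random translations keep the larger densities summably rare.

Section \ref{sec:prelim} contains notation and three simple lemmas. Theorem A is proved in Section \ref{sec:test}. In Sections \ref{sec:block} and \ref{sec:iter} we construct the set for Theorem B, whose proof is completed in Section \ref{sec:exact}. Theorems C and D are proved in Sections \ref{sec:CYZ} and \ref{sec:min}.

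\section{Notation and Preliminaries}\label{sec:prelim}

The letters $C,c$ denote positive constants depending at most on the dimension. Let $\Sigma=\{0,1\}^{\mathbb N}$ and $a(\e)=\sum_k\e_k2^{-k}$. A \emph{cylinder of generation $k$} is the set of sequences beginning with a given word $p$ of length $k$. We write $p\e$ for concatenation and $\mathbf 0=00\cdots$. The symbol $|\cdot|$ denotes Lebesgue measure, the fair coin measure on $\Sigma$, and their product.

For a continuous function $b:\Sigma\to\R$ put
\[
Y^b_x(\e)=a(\e)x+b(\e),\qquad \pi(x,\e)=(x,Y^b_x(\e)),\qquad E(b)=\pi([0,1]\times\Sigma).
\]
We drop the superscript when $b$ is understood. The set $E(b)$ is compact and contains a unit segment of each slope in $[0,1]$. If it is null, then the union of four rotated copies of it is a Besicovitch set. Define
\[
\Phi_b(x,\e;r)=\big|\{\e':|Y^b_x(\e')-Y^b_x(\e)|\le r\}\big|.
\]
Clearly
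\begin{equation}\label{eq:stab}
\Phi_b(x,\e;r)\le\Phi_{b'}(x,\e;r+2\|b-b'\|_\infty).
\end{equation}

In $\R^d$ we define $\varphi$ as in \eqref{eq:I}, with $s^d$ in place of $s^2$. The following reduction is standard.

\begin{lemma}[regularization]\label{lem:reg}
If $\varphi(1)=0$, then $\varphi\equiv0$ and $\HH^h(\R^d)=0$. Otherwise $h^*(r)=r^d\varphi(r)$ is a continuous gauge, and $\HH^{h^*}\le\HH^h\le C\HH^{h^*}$.
\end{lemma}

\begin{proof}
A set of diameter $r$ can be covered by $C(r/s)^d$ sets of diameter at most $s$, for any $s\le r$. This gives the statements about the measures. If $r<r'$ and $s\le r'$, then $(r'/s)^dh(s)\ge h^*(r)$, both when $s\le r$ and when $s>r$. So $h^*$ is nondecreasing. As $\varphi$ is nonincreasing, both functions are continuous.
\end{proof}

In the degenerate case we may replace $h$ by $r^d$. After multiplying by a constant, we thus assume, except in Section \ref{sec:CYZ}, that
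\[
h(r)=r^d\varphi(r),\qquad \varphi\ge1\text{ is continuous and nonincreasing}.
\]
We put $\varphi(r)=\varphi(1)$ for $r>1$.

\begin{lemma}[covering]\label{lem:cover}
Let $X\subset[0,1]$ be an interval, $J$ a cylinder, and $A\ge1$. If $\osc_JY_x\le Ar$ for all $x\in X$, then $\pi(X\times J)$ can be covered by $CA(|X|/r+1)$ sets of diameter at most $r$.
\end{lemma}

\begin{proof}
The set lies within vertical distance $Ar$ of a segment over $X$ with slope in $[0,1]$.
\end{proof}

Let $\MM$ be the centered Hardy--Littlewood maximal operator on $\R$. It satisfies $|\{\MM\nu>\tau\}|\le C\nu(\R)/\tau$ for finite positive measures $\nu$.

\begin{lemma}\label{lem:max}
Let $g\ge0$ be integrable on $\R$, and let $\bar g\le\tau/4$, where $\tau>0$. Then
\[
\int_{\{\MM g>\tau\}}g\le\frac C\tau\,\|g-\bar g\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $G=\{g>\tau/2\}$. The weak type inequality for $g1_G$ gives $|\{\MM g>\tau\}|\le C\tau^{-1}\int_Gg$. Hence the left side is at most
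\[
\int_Gg+\frac\tau2|\{\MM g>\tau\}|\le C\int_Gg.
\]
On $G$ we have $g-\bar g\ge g/2$, so $g\le 8(g-\bar g)^2/\tau$.
\end{proof}

\section{The integral test}\label{sec:test}

\subsection{The convergent case}
Theorem A\,(i) is contained in the following statement.

\begin{theorem}\label{thm:lower}
Suppose $\II(h)<\infty$, and let $E\subset\R^2$ have $\sigma$-finite $\HH^h$-measure. Then for almost every $e\in\mathbb S^1$, all lines $l$ parallel to $e$ satisfy $\HH^1(l\cap E)=0$.
\end{theorem}

\begin{proof}
Let $f^*_\delta(e)$ be the supremum of the averages of $|f|$ over $1\times\delta$ rectangles with long side parallel to $e$. We use C\'ordoba's inequality (\cite{Cor}; for this form see \cite{Bou,Wol}):
\begin{equation}\label{eq:cordoba}
\|f^*_\delta\|_{L^2(\mathbb S^1)}\le C(\log(1/\delta))^{1/2}\|f\|_{L^2(\R^2)},\qquad 0<\delta\le1/2.
\end{equation}
Put $\delta_j=2^{-2^j}$. The part of $\II(h)$ over $[\delta_j,\delta_{j-1}]$ is at least $c2^j/\varphi(\delta_j)$. Therefore $\sigma_n=\sum_{j\ge n}2^j/\varphi(\delta_j)$ tends to zero.

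We may assume $\HH^h(E)<\Lambda<\infty$. Given $n$, cover $E$ by discs of radii $r_i\in(0,\delta_n]$ with $\sum_i h(r_i)<\Lambda$. Let $\Lambda_j$ be the part of this sum with $\delta_{j+1}<r_i\le\delta_j$, and let $G_j$ be the union of the doubles of the corresponding discs. Then $|G_j|\le C\Lambda_j/\varphi(\delta_j)$. Every unit segment $l$ parallel to $e$ satisfies
\[
\HH^1(l\cap E)\le F_n(e):=\sum_{j\ge n}(1_{G_j})^*_{\delta_{j+1}}(e).
\]
By \eqref{eq:cordoba} and the Cauchy--Schwarz inequality,
\[
\|F_n\|_2\le C\sum_{j\ge n}\Big(\frac{2^j\Lambda_j}{\varphi(\delta_j)}\Big)^{1/2}\le C(\sigma_n\Lambda)^{1/2}.
\]
Thus $\inf_nF_n=0$ almost everywhere, which proves the theorem.
\end{proof}

\subsection{The divergent case}
For a sequence $t=(t_k)$ in $[0,1]$, put $b_t(\e)=-\sum_k\e_k2^{-k}t_k$. Then $Y_x=Y_x^{b_t}$ is the series \eqref{eq:series}. Theorem A\,(ii) is the case $d=2$ of the next result.

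\begin{theorem}\label{thm:null}
Let $d\ge2$ and suppose $\int_0^1\varphi(r)^{-1/(d-1)}\,dr/r=\infty$. Then there is a sequence $t$ for which
\[
E=\big\{(x,Y_x(\e^1),\dots,Y_x(\e^{d-1})):x\in[0,1],\ \e^1,\dots,\e^{d-1}\in\Sigma\big\}
\]
satisfies $\HH^h(E)=0$. A finite union of rotated copies of $E$ is a compact Lebesgue null set containing unit segments in all directions.
\end{theorem}

\begin{proof}
Put $v_k=\varphi(4^{-k})^{-1/(d-1)}$ and $S_k=v_1+\dots+v_k$. Then $v_k$ is nonincreasing and $S_k\to\infty$. By the Abel--Dini theorem,
\[
\sum_k\frac{v_k}{S_k}=\infty,\qquad\sum_k\frac{v_k}{S_k^d}<\infty.
\]
Call $k$ \emph{active} if $v_k/S_k\ge2^{-k}$. Let $\Delta_k=v_k/S_k$ for active $k$, and $\Delta_k=0$ otherwise. Then $\Delta_k\to0$ and $\sum_k\Delta_k=\infty$. Define
\[
T_k=\sum_{i<k}\Delta_i,\qquad t_k=\dist(T_k,2\mathbb Z),\qquad X_k=[0,1]\cap[t_k-\Delta_k,t_k+\Delta_k].
\]
Every $x\in[0,1]$ lies in $X_k$ for infinitely many active $k$, namely those for which $[T_k,T_{k+1})$ meets $x+2\mathbb Z$.

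Let $k$ be active and $x\in X_k$. Since $\Delta_i\le\Delta_k$ for $i\ge k$, we have $|x-t_i|\le(1+i-k)\Delta_k$ for $i\ge k$. So for every cylinder $J$ of generation $k$,
\begin{equation}\label{eq:osc0}
\osc_JY_x\le\sum_{i>k}2^{-i}(1+i-k)\Delta_k=3r_k,\qquad r_k:=2^{-k}\Delta_k\ge4^{-k}.
\end{equation}
The part of $E$ over $X_k$ is therefore contained in $2^{k(d-1)}$ tubes of length $C\Delta_k$ and radius $Cr_k$. It can be covered by $C2^{kd}$ sets of diameter at most $r_k$, at a total cost of at most
\[
C2^{kd}h(r_k)=C\Delta_k^d\varphi(r_k)\le C\Delta_k^dv_k^{1-d}=C\frac{v_k}{S_k^d}.
\]
Summing over the active $k\ge k_0$ and letting $k_0\to\infty$ gives $\HH^h(E)=0$. Since $\varphi\ge1$, the set $E$ is also Lebesgue null. It contains a segment with direction vector $(1,u)$ for every $u\in[0,1]^{d-1}$, and the last assertion follows.
\end{proof}

\begin{remark}
For $d=2$ and $h(r)=r^2\log(1/r)$ one can take $t_k=\sin^2(\ln\ln k)$ for $k\ge3$. The covering above applies with $\Delta_k=1/(k\ln k)$, and its cost at step $k$ is $O(1/(k\ln^2k))$.
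\end{remark}

\section{Construction of the building block $\beta$}\label{sec:block}

In Sections \ref{sec:block}--\ref{sec:exact} we assume that $d=2$, $\II(h)=\infty$, and $\varphi(r)\to\infty$ as $r\to0$. Put $\psi(r)=r\varphi(r)$.

\subsection{The construction}
We have $\psi(r)\ge r$, and $\liminf_{r\to0}\psi(r)=0$ because $\II(h)=\infty$. So for $0<\lambda\le1$ we may define
\[
\rho(\lambda)=\max\{r>0:\psi(r)\le\lambda\},\qquad w(\lambda)=\frac{\rho(\lambda)}\lambda=\frac1{\varphi(\rho(\lambda))}.
\]
Both functions are nondecreasing and tend to zero with $\lambda$. If $\varphi(4^{-k})\le2^k$, then $\rho(2^{-k})\ge4^{-k}$. Hence $w(2^{-k})+2^{-k}\ge1/\varphi(4^{-k})$ for all $k$, and
\begin{equation}\label{eq:wdiv}
\sum_kw(2^{-k})=\infty.
\end{equation}

The block depends on an integer $L\ge1$, a nondegenerate closed interval $I\subset[0,1]$, and a large integer $K$. It will later be scaled by $2^{-K}$. For $i\ge1$ put
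\[
B=2^{10L},\qquad w_i=w(2^{-K}B^{1-i}),\qquad r_i=B^{1-i}w_i,
\]
and let $\psi_K(r)=r\varphi(2^{-K}r)$. Then $r_{i+1}\le r_i/B$ and $2^{-K}r_i=\rho(2^{-K}B^{1-i})$. Consequently
\begin{equation}\label{eq:psiK}
\psi_K(r)\ge B^{1-i}\quad(r\ge r_i),\qquad\psi_K(r)\ge r/w_i\quad(r\le r_i).
\end{equation}
By \eqref{eq:wdiv} and monotonicity, there is a least $N$ with $B(w_1+\dots+w_N)\ge|I|$. Define steps and sites by
\[
\Delta_i=\begin{cases}Bw_i,&i\le N,\\0,&i>N,\end{cases}
\qquad s_1=\min I,\qquad s_{i+1}=s_i+\Delta_i.
\]
The steps are nonincreasing, and $B^{-i}\Delta_i=r_i$ for $i\le N$. Also $\Delta_1\to0$ as $K\to\infty$. We assume $\Delta_1\le1$, so that $s_i\in[0,2]$. The intervals
\[
W_i=[s_i,s_i+w_i],\qquad1\le i\le N,
\]
are called \emph{windows}. Each is the initial $1/B$ portion of $[s_i,s_{i+1}]$, so together they cover a part of $I$ of length at least $|I|/B$.

Group the binary digits of $\e$ into base $B$ digits $\alpha_i$, so that $a(\e)=\sum_i\alpha_iB^{-i}$. A cylinder of \emph{level} $j$ is one that fixes $\alpha_1,\dots,\alpha_j$, and $J_j(\e)$ is the one containing $\e$. \emph{Siblings} are distinct cylinders of level $j$ inside one cylinder of level $j-1$. To the cylinders $J$ of positive level attach independent random variables $\omega_J$, uniform on $[0,\frac12]$. Define $\beta:\Sigma\to[-2,2]$ by
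\begin{equation}\label{eq:beta}
Y_x(\e)=Y^\beta_x(\e)=\sum_{i\ge1}B^{-i}\big(\alpha_i(x-s_i)+\Delta_i\,\omega_{J_i(\e)}\big).
\end{equation}

\subsection{Properties of $\beta$}
Fix $x$. For a cylinder $J$ of level $j\ge0$, let the \emph{hull} $H_J$ be the smallest interval containing $Y_x(J)$ for all values of the $\omega$'s of levels greater than $j$. The hulls are nested in the same way as the cylinders. Those of level $j$ are the translates of one interval by the $j$-th partial sums of \eqref{eq:beta}. Since $|x-s_i|\le|x-s_{j+1}|+(i-j-1)\Delta_{j+1}$ for $i>j$, their common length is
\begin{equation}\label{eq:hull}
\ell_j=\sum_{i>j}B^{-i}\Big((B-1)|x-s_i|+\frac{\Delta_i}2\Big)\le B^{-j}\Big(|x-s_{j+1}|+\frac{2\Delta_{j+1}}B\Big).
\end{equation}
In particular, if $i\le N$ and $J$ has level $i-1$, then
\begin{equation}\label{eq:oscbeta}
\osc_JY_x\le3r_i\quad(x\in W_i),\qquad\osc_JY_x\le3Br_i\quad(x\in[s_i,s_{i+1}]).
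\end{equation}

The function $\beta+s_{N+1}a$ is constant on cylinders of level $N$. So for $x\ne s_{N+1}$, the image under $Y_x$ of the coin measure restricted to $J$ has a bounded density $g_J$. We write $g=g_\Sigma$.

\begin{lemma}[second moment]\label{lem:L2}
If $0\le j\le N$ and $x\notin\{s_{j+1},\dots,s_{N+1}\}$, then
\[
\sum_{J\text{ of level }j}\EE\|g_J\|_2^2\le18\sum_{i=j+1}^N\frac{\Delta_i}{(x-s_i)^2}+\frac1{|x-s_{N+1}|}.
\]
\end{lemma}

\begin{proof}
Expand the squares down to level $N$. The diagonal terms sum to $1/|x-s_{N+1}|$. The remaining terms are the products $\langle g_{J'},g_{J''}\rangle$ over ordered pairs of siblings of level $i$, where $j<i\le N$. Such a product equals
\[
\lim_{\eta\to0}\frac1{2\eta}\big|\{(\e,\e')\in J'\times J'':|Y_x(\e)-Y_x(\e')|\le\eta\}\big|.
\]
Fix $(\e,\e')\in J'\times J''$. Summing as in \eqref{eq:hull} gives
\[
\big|Y_x(\e)-Y_x(\e')-(a(\e)-a(\e'))(x-s_i)\big|\le2r_i.
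\]
Moreover, $Y_x(\e)-Y_x(\e')$ is the sum of $r_i\omega_{J'}$ and an independent variable, so it has density at most $2/r_i$. For $\eta\le r_i$ it follows that
\[
\frac1{2\eta}\mathbb P\big(|Y_x(\e)-Y_x(\e')|\le\eta\big)\le\frac2{r_i}\,1_{\{|a(\e)-a(\e')|\le u\}},\qquad u=\frac{3r_i}{|x-s_i|}.
\]
A point of $B^{-i}\mathbb Z\cap(0,1)$ lies between $a(\e)$ and $a(\e')$. So, over all siblings of level $i$, the pairs with $|a(\e)-a(\e')|\le u$ have total measure at most $B^iu^2$. By Fatou's lemma, level $i$ contributes at most $2B^iu^2/r_i=18\Delta_i/(x-s_i)^2$.
\end{proof}

Call $(x,\e)\in[0,1]\times\Sigma$ \emph{bad} if $\Phi_\beta(x,\e;r)>17\psi_K(r)$ for some $r>0$. The key estimate says that the bad set is smaller than the windows by a factor of order $L$.

\begin{proposition}\label{prop:block}
Fix $L$ and $I$. For every sufficiently large $K$, the $\omega_J$ can be chosen so that the bad set has measure at most $C|I|/(LB)$.
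\end{proposition}

\begin{proof}
Let $f(x)=\EE\,|\{\e:(x,\e)\text{ is bad}\}|$. It suffices to show
\begin{equation}\label{eq:goal}
\int_0^1f(x)\,dx\le\frac{C|I|}{LB}+o(1)\qquad(K\to\infty).
\end{equation}

\noindent\textbf{Step 1: points outside $I$.} Suppose $\gamma=\dist(x,I)>0$. For large $K$ all sites are at distance at least $\gamma/2$ from $x$, and Lemma \ref{lem:L2} gives $\EE\|g\|_2^2\le C\gamma^{-2}$. Only radii $r<1$ can make a point bad, so at a bad point $\MM g(Y_x(\e))>\varphi(2^{-K})$. Lemma \ref{lem:max} with $\bar g=0$ yields $f(x)\le C\gamma^{-2}/\varphi(2^{-K})$. By bounded convergence, $[0,1]\setminus I$ contributes $o(1)$ to \eqref{eq:goal}.

\smallskip
\noindent\textbf{Step 2: decomposition of $I$.} Put $\Delta_0=\Delta_1$ and
\[
V_m=[s_m-\Delta_{m-1}/8,\ s_{m+1}-\Delta_m/8),\qquad1\le m\le N.
\]
These intervals cover $I$ up to a set of length $o(1)$. Call $m$ \emph{regular} if $\Delta_{m+L}\ge\Delta_m/2$; this forces $m+L\le N$. For any other $m$,
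\[
|V_m|=\Delta_m+\tfrac18(\Delta_{m-1}-\Delta_m)\le2(\Delta_m-\Delta_{m+L})+\tfrac18(\Delta_{m-1}-\Delta_m).
\]
By telescoping, these intervals have total length at most $(2L+1)\Delta_1=o(1)$. From now on let $x\in V_m$, with $m$ regular.

\smallskip
\noindent\textbf{Step 3: large radii.} Let $1\le j<m$. Then $x\ge s_{j+1}-\Delta_j/8$, whence
\[
|x-s_{j+1}|\le x-s_j-\tfrac34\Delta_j.
\]
The hulls of two siblings of level $j$ differ by a translation of size at least $B^{-j}(x-s_j-\Delta_j/2)$. By \eqref{eq:hull}, the gap between them is at least
\[
B^{-j}\Delta_j\Big(\frac14-\frac2B\Big)\ge\frac{r_j}8.
\]
Since the hulls are nested and $r_j$ decreases, any two hulls of level $j$ are $r_j/8$-separated. For $r_{j+1}\le r\le r_j$, an interval of length $2r$ thus meets at most 17 of them, and \eqref{eq:psiK} gives
\[
\Phi_\beta(x,\e;r)\le17B^{-j}\le17\psi_K(r).
\]
For $r\ge r_1$ we have $\psi_K(r)\ge1$. So only radii $r<r_m$ can make $(x,\e)$ bad. By \eqref{eq:psiK}, a bad point satisfies $\MM g(Y_x(\e))>8/w_m$. Lemma \ref{lem:max} now gives
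\begin{equation}\label{eq:f}
f(x)\le Cw_m\,\EE\|g-\bar g\|_2^2\quad\text{for every random function }\bar g\le\frac2{w_m}=\frac{2B}{\Delta_m}.
\end{equation}

\noindent\textbf{Step 4: conditional expectations.} For $m\le j\le N$, let $\bar g_j$ be the conditional expectation of $g$ given the $\omega$'s of levels less than $j$. Under this conditioning the functions $g_J$ of level $j$ are independent. Hence $\EE\|g-\bar g_j\|_2^2$ is bounded by the sum in Lemma \ref{lem:L2}. For $i>m$ we have
\begin{equation}\label{eq:far}
s_i-x\ge\Delta_m/8\ge\Delta_i/8,
\end{equation}
and so
\[
\frac{\Delta_i}{(s_i-x)^2}\le9\Big(\frac1{s_i-x}-\frac1{s_{i+1}-x}\Big).
\]
It follows that
\begin{equation}\label{eq:var}
\EE\|g-\bar g_j\|_2^2\le\frac C{s_{j+1}-x}.
\end{equation}

Next we bound $\bar g_j$ pointwise. For $J$ of level $i$, $1\le i\le N$, let $H_J^+$ be the union of the hulls $H_J$ over all values of $\omega_J$. This interval lies in the hull of the parent of $J$, and its length is
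\[
\ell_i+r_i/2\le B^{-i}(|x-s_i|+2\Delta_i).
\]
For the $B$ children of one cylinder, these intervals are translates with spacing $B^{-i}|x-s_i|$. So at most
\[
n_i=\min\Big(B,\ 2+\frac{2\Delta_i}{|x-s_i|}\Big)
\]
of them contain a given point. If $J$ has level $j$, the conditional expectation of $g_J$ is supported in $H^+_J$. Averaging over $\omega_J$ shows that it is at most $B^{-j}\cdot2/r_j=2/\Delta_j$. The hulls of level $m-1$ are disjoint by Step 3, so
\begin{equation}\label{eq:mean}
\bar g_j\le\frac2{\Delta_j}\,n_mn_{m+1}\cdots n_j.
\end{equation}

\noindent\textbf{Step 5: conclusion.} By \eqref{eq:mean}, $\bar g_m\le2B/\Delta_m$. Then \eqref{eq:f}, \eqref{eq:far} and \eqref{eq:var} give $f(x)\le C/B$. We use this when $|x-s_m|<\Delta_m/L$. Over all $m$, such points form a set of length at most $2|I|/L+o(1)$.

If $|x-s_m|\ge\Delta_m/L$, take $j=m+L$. By regularity, \eqref{eq:far} and \eqref{eq:mean},
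\[
\bar g_j\le\frac4{\Delta_m}(2+2L)18^L\le\frac{2B}{\Delta_m},\qquad s_{j+1}-x\ge\frac{L\Delta_m}2.
\]
Now \eqref{eq:f} and \eqref{eq:var} give $f(x)\le C/(LB)$. This proves \eqref{eq:goal}.
\end{proof}

\section{Construction of $E_h$}\label{sec:iter}

\subsection{One pass}
Call $b':\Sigma\to\R$ \emph{simple} if, for some $\sigma\in[0,2]$, the function $b'+\sigma a$ is constant on each cylinder of some generation. Let $b'$ be simple, and let $\beta$ be a block with parameters $L,I,K$, where $K$ exceeds that generation. Given numbers $\xi_p\in[0,1]$ indexed by the words $p$ of length $K$, define
\[
b''(p\e)=b'(p\mathbf 0)+2^{-K}(\xi_p+\beta(\e)).
\]
We say that $b''$ arises from $b'$ by a \emph{pass over $I$}. It is again simple, and
\begin{equation}\label{eq:pass}
Y_x^{b''}(p\e)=Y_x^{b'}(p\mathbf 0)+2^{-K}\big(\xi_p+Y_x^\beta(\e)\big),\qquad\|b''-b'\|_\infty\le5\cdot2^{-K}.
\end{equation}

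\begin{lemma}\label{lem:pass}
Fix $b'$, $L$ and $I$. For every sufficiently large $K$ one can choose $\beta$ and $(\xi_p)$ so that, outside a subset of $[0,1]\times\Sigma$ of measure at most $C|I|/(LB)$,
\[
\Phi_{b''}(x,\e;r)\le19\psi(r)\qquad\text{for all }0<r\le21\cdot2^{-K}.
\]
\end{lemma}

\begin{proof}
Take $\beta$ from Proposition \ref{prop:block}, and let the $\xi_p$ be independent and uniform on $[0,1]$. The sequences beginning with $p$ contribute $2^{-K}\Phi_\beta(x,\e;2^Kr)$ to $\Phi_{b''}(x,p\e;r)$. This is at most $17\psi(r)$ unless $(x,\e)$ is bad.

For the other sequences, fix $x\ne\sigma$. The law of $Y^{b'}_x$ has a density bounded by a number $\Gamma(x)$ independent of $K$. Fix also $p$, $\e$, and all $\xi_{p'}$ with $p'\ne p$. Then $y=Y_x^{b''}(p\e)$ is uniformly distributed on an interval $T$ of length $2^{-K}$. Push forward under $Y_x^{b''}$ the coin measure on the sequences not beginning with $p$, and let $\nu$ be its restriction to the closed $21\cdot2^{-K}$-neighborhood of $T$. This measure does not depend on $\xi_p$, and $\nu(\R)\le C\Gamma(x)2^{-K}$ by \eqref{eq:pass}. The weak type inequality gives
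\[
\mathbb P\big(\MM\nu(y)>\varphi(21\cdot2^{-K})\big)\le\frac{C\Gamma(x)}{\varphi(21\cdot2^{-K})}.
\]
Outside this event, the other sequences contribute at most $2\psi(r)$ for all $r\le21\cdot2^{-K}$. By bounded convergence, the expected measure of the set of $(x,p\e)$ at which the event occurs tends to zero as $K\to\infty$. A suitable choice of $(\xi_p)$ proves the lemma.
\end{proof}

\subsection{The iteration}
Starting from $b_0=0$, we obtain $b_1,b_2,\dots$ by successive passes, each chosen according to Lemma \ref{lem:pass}. Let $K_n$ be the parameter $K$ of the $n$-th pass. We take it so large that $\Delta_1\le1/n$ in this pass and, for $n\ge2$,
\begin{equation}\label{eq:Kn}
20\cdot2^{-K_n}\le2^{-K_{n-1}}r_N,
\end{equation}
where $r_N$ belongs to the preceding pass.

The passes are arranged in finite \emph{rounds} $q=1,2,\dots$. Throughout round $q$ we use $L=q^2$ and $B=2^{10L}$. Begin the round with $U_0=[0,1]$. Given a finite union $U_j$ of nondegenerate closed intervals, make one pass over each component, and remove from that component the windows of its pass. Let $U_{j+1}$ be the closure of what remains. Then $|U_{j+1}|\le(1-1/B)|U_j|$. The round ends when the passes over the first $U_j$ with $|U_j|\le B^{-2}$ have been made. Denote this last set by $U_*$. Within each round:

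\smallskip
\noindent(R1) the intervals $I$ of the passes have total length at most $B$;

\noindent(R2) the sets $I\cap W_i$, over all passes, have disjoint interiors and cover $[0,1]\setminus U_*$;

\noindent(R3) the sets $I\cap[s_i,s_{i+1}]$, over the passes made over $U_*$, have disjoint interiors and cover $U_*$.
\smallskip

By \eqref{eq:pass} and \eqref{eq:Kn}, $b_n$ converges uniformly to a continuous function $b$, with
\begin{equation}\label{eq:tail}
\|b-b_n\|_\infty\le10\cdot2^{-K_{n+1}}.
\end{equation}
We set $E_h=E(b)$.

Consider any pass, and put $\rho_i=2^{-K}r_i$ for $i\le N$. Let $J$ be a cylinder with
\begin{equation}\label{eq:J}
|J|=2^{-K}B^{1-i}=\psi(\rho_i).
\end{equation}
Combining \eqref{eq:oscbeta} with \eqref{eq:pass}--\eqref{eq:tail}, we obtain
\begin{equation}\label{eq:oscb}
\osc_JY^b_x\le4\rho_i\quad(x\in W_i),\qquad\osc_JY^b_x\le4B\rho_i\quad(x\in[s_i,s_{i+1}]).
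\end{equation}

\section{Generalized Hausdorff measure of $E_h$}\label{sec:exact}

The conditions in Theorem B are necessary. The first is forced by Theorem A\,(i). If the second fails, then $\varphi$ is bounded and $\HH^h$ vanishes on Lebesgue null sets. Sufficiency follows from the next theorem; note that $\HH^h(E_h)<\infty$ and $\varphi\to\infty$ imply $|E_h|=0$.

\begin{theorem}\label{thm:exact}
Let $\pi$ be the parametrization of $E_h$. For every Borel set $S\subset[0,1]\times\Sigma$,
\[
c|S|\le\HH^h(\pi(S))\le C|S|.
\]
\end{theorem}

\begin{proof}
\emph{Lower bound.} By (R1), the exceptional sets of Lemma \ref{lem:pass} in round $q$ have total measure at most $C/q^2$. So almost every $(x,\e)$ belongs to only finitely many exceptional sets. For such a point, for large $n$, and for $2^{-K_{n+1}}\le r\le2^{-K_n}$, we get from \eqref{eq:stab} and \eqref{eq:tail} that
\[
\Phi_b(x,\e;r)\le\Phi_{b_n}(x,\e;21r)\le19\psi(21r)\le400\psi(r).
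\]
Let $S_\delta$ be the set of points of $S$ at which $\Phi_b(x,\e;r)\le400\psi(r)$ for all $r\le\delta$. Then $|S_\delta|\to|S|$ as $\delta\to0$. If $U\subset\R^2$ is closed and has diameter $r\le\delta$, Fubini's theorem gives
\[
|S_\delta\cap\pi^{-1}(U)|\le r\cdot400\psi(r)=400h(r).
\]
Hence $|S|\le400\,\HH^h(\pi(S))$.

\emph{Upper bound.} By countable subadditivity, it suffices to treat $S=X\times J_0$, where $X$ is an interval and $J_0$ a cylinder. Take a round so late that all its parameters $K$ exceed the generation of $J_0$. Fix one of its passes and an index $i\le N$, and divide $J_0$ into cylinders $J$ as in \eqref{eq:J}. Note that $h(\rho_i)=\rho_i|J|$. By Lemma \ref{lem:cover} and \eqref{eq:oscb}, the set $\pi((X\cap I\cap W_i)\times J_0)$ has a cover by sets of diameter at most $\rho_i$, of cost at most
\[
C\big(|X\cap I\cap W_i|+\rho_i\big)|J_0|.
\]
For the passes over $U_*$ we likewise cover $\pi((I\cap[s_i,s_{i+1}])\times J_0)$ at cost at most
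\[
CB\big(|I\cap[s_i,s_{i+1}]|+\rho_i\big)|J_0|.
\]
In each pass $\sum_iB\rho_i\le2B\rho_1=2^{1-K}\Delta_1\le2^{1-K}$. By (R2) and (R3), we obtain a cover of $\pi(S)$ of total cost at most
\[
C\Big(|X|+B|U_*|+\sum_n2^{-K_n}\Big)|J_0|,
\]
where $n$ runs over the passes of the round. As $q\to\infty$, the diameters tend to zero and this bound tends to $C|X||J_0|$.
\end{proof}

\section{Generalized Hausdorff measure of $E_{\{M_n\}}$}\label{sec:CYZ}

In this section $h(r)=r^2\log(1/r)$. Let $M_1<M_2<\cdots$ be powers of 2, and put $\kappa_0=0$ and $\kappa_n=M_1+\dots+M_n\le2M_n$. By \cite[\S\,4]{CYZ}, the set $E_{\{M_n\}}$ is $\pi([\frac12,\frac34]\times\Sigma)$, where $\pi$ is associated with $b_t$ and
\[
t_{\kappa_{n-1}+j}=\frac{j-1}{M_n},\qquad1\le j\le M_n.
\]
We shall see that its vertical sections are modelled on the series
\[
Z_\theta(\e)=\sum_{i\ge1}\e_i(i-\theta)2^{-i}.
\]
Put $\Psi(\theta,\e;\varrho)=|\{\e':|Z_\theta(\e')-Z_\theta(\e)|\le\varrho\}|$. The next lemma is a deterministic analogue of the unboundedness of local times for asymmetric Cauchy processes (cf.\ \cite{MT}).

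\begin{lemma}[unbounded density]\label{lem:unb}
The ratio $\Psi(\theta,\e;\varrho)/\varrho$ is unbounded over $\theta\in(0,1)$, $\e\in\Sigma$, $\varrho>0$.
\end{lemma}

\begin{proof}
For fixed $\e$, let $A$ be the set of $\e'$ such that $a(\e')\ne a(\e)$ and $Z_\theta(\e')=Z_\theta(\e)$ for some $\theta\in(0,1)$. The difference $Z_\theta(\e')-Z_\theta(\e)$ is affine in $\theta$, with slope $a(\e)-a(\e')$. By Fubini's theorem and Fatou's lemma,
\begin{equation}\label{eq:cross}
\liminf_{\varrho\to0}\int_0^1\frac{\Psi(\theta,\e;\varrho)}{2\varrho}\,d\theta\ge\int_A\frac{d\e'}{|a(\e)-a(\e')|}.
\end{equation}
We choose $\e$ so that the right side is infinite. Let its digits equal 1 exactly at the places $i_1<i_2<\cdots$, where $i_1$ is large and
\[
i_{q+1}=i_q+\lceil\log_2i_q\rceil+3.
\]
Then $i_q=O(q\log q)$, so $\sum_q1/i_q=\infty$.

Fix $i=i_q$. The oscillation of $Z_{-i}=ia+Z_0$ on a cylinder of generation $l$ is $2^{-l}(i+l+2)$. Write $\e=p1u$, where $p$ has length $i-1$. Since $u$ begins with $\lceil\log_2i\rceil+2$ zeros, $0\le Z_{-i}(u)\le1$. Consider $\e'=p0\bar v$, where $\bar v$ is obtained from $v\in\Sigma$ by interchanging zeros and ones. Put
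\[
s(v)=a(u)+a(v),\qquad F(v)=Z_{-i}(u)+Z_{-i}(v)-2.
\]
Since $Z_{-i}(\bar v)=i+2-Z_{-i}(v)$, we have
\begin{equation}\label{eq:diff}
a(\e)-a(\e')=2^{-i}s(v),\qquad Z_\theta(\e)-Z_\theta(\e')=2^{-i}\big(F(v)-\theta s(v)\big).
\end{equation}

Choose $l$ with $1/(32i^2)<2^{-l}\le1/(16i^2)$. For a cylinder of generation $l$, the convex hull of its image under $Z_{-i}$ has length at most $1/(8i)$. These intervals cover $[0,i+2]$. Indeed, $Z_{-i}(p'100\cdots)<Z_{-i}(p'011\cdots)$ for every word $p'$, so in lexicographic order each interval begins before its predecessor ends. One of them therefore contains $2-Z_{-i}(u)+1/(2i)$. On the corresponding cylinder $J$ we have $0<F<1/i$.

For $v\in J$,
\[
i\,s(v)=F(v)+2-Z_0(u)-Z_0(v).
\]
This gives $s(v)\le3/i$. Hence $u$ and $v$ begin with at least $\log_2i-3$ zeros, and $Z_0(u)+Z_0(v)\le1$ because $i$ is large. The same identity now gives $s(v)\ge1/i$. Thus $0<F(v)/s(v)<1$, and $\e'\in A$ by \eqref{eq:diff}. These $\e'$ contribute at least
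\[
2^{-i-l}\cdot\frac{2^ii}3\ge\frac1{96i}
\]
to the right side of \eqref{eq:cross}. Different $q$ give disjoint sets of $\e'$, so the integral diverges.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $n$ be large and $M=M_n$. For $x\in[\frac12,\frac34]$ write
\[
x=\frac{j+\theta}M\quad(j\in\mathbb Z,\ 0\le\theta<1),\qquad k=\kappa_{n-1}+j+1,\qquad r=\frac{2^{-k}}M.
\]
Then $\log(1/r)\le CM$, and $x-t_{k+i}=(\theta-i)/M$ for $1\le i\le\kappa_n-k$. Since $\kappa_n-k\ge M/4-1$, every word $p$ of length $k$ satisfies
\begin{equation}\label{eq:model}
Y_x(p\e)=Y_x(p\mathbf 0)-r\big(Z_\theta(\e)+O(M2^{-M/4})\big).
\end{equation}
Consider the rectangle in $[\frac12,\frac34]\times\Sigma$ on which $j$ and $p$ are fixed. By Lemma \ref{lem:cover}, its image can be covered by $C2^k$ sets of diameter at most $r$. The cost is at most $C2^kh(r)\le C2^{-k}/M$. Summing, and letting $n\to\infty$, we obtain
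\begin{equation}\label{eq:ac}
\HH^h(\pi(S))\le C|S|
\end{equation}
for products $S$ of an interval and a cylinder, and hence for all measurable $S\subset[\frac12,\frac34]\times\Sigma$.

Fix $\Lambda>1$. By Lemma \ref{lem:unb} and the uniform continuity of $(\theta,\e)\mapsto Z_\theta(\e)$, there are a dyadic interval $\Theta\subset(0,1)$, a cylinder $J$ and $\varrho>0$ with
\[
\Psi(\theta,\e;\varrho)\ge\Lambda\varrho\qquad\text{on }\Theta\times J.
\]
The condition $\theta\in\Theta$ prescribes a fixed block of binary digits of $x$, starting at place $\log_2M_n+1$. These conditions are independent along a subsequence, so almost every $x$ satisfies infinitely many of them. For such an $x$, the conditions $(\e_{k+1},\e_{k+2},\dots)\in J$ for different large $n$ are independent and have probability $|J|$. Thus almost every $(x,\e)$ satisfies both conditions for infinitely many $n$. For large $n$ of this kind, \eqref{eq:model} gives, with $R=2\varrho r$,
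\[
\Phi_{b_t}(x,\e;R)\ge2^{-k}\Lambda\varrho=\tfrac12\Lambda MR\ge c\Lambda R\log(1/R).
\]

Let $\mu$ be the image under $\pi$ of the product measure on $[\frac12,\frac34]\times\Sigma$. All slopes lie in $[0,1]$, so the disc $D(z,3R)$ about $z=\pi(x,\e)$ has $\mu$-measure at least $c\Lambda h(R)$. Since $\Lambda$ is arbitrary, almost every $(x,\e)$ is mapped into
\[
G=\Big\{z:\limsup_{R\to0}\frac{\mu(D(z,R))}{h(R)}=\infty\Big\}.
\]
As $\mu$ is finite and $h$ is doubling, the $5r$-covering theorem gives $\HH^h(G)=0$. The rest of $E_{\{M_n\}}$ is the image of a null set, so it has measure zero by \eqref{eq:ac}.
\end{proof}

\section{Minimality}\label{sec:min}

Both planar constructions have the following property.

\smallskip
\noindent(F) For every $x\in[0,1]$ and $\eta>0$ there is a $k$ such that $\osc_JY_x\le\eta|J|$ for all cylinders $J$ of generation $k$.
\smallskip

For the set in Theorem \ref{thm:null} this follows from \eqref{eq:osc0}. For $E_h$ it follows from (R2), (R3) and \eqref{eq:oscb}, since $4B\rho_i=4\Delta_i|J|\le4|J|/n$ in the $n$-th pass.

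\begin{theorem}\label{thm:min}
Suppose $b$ satisfies \emph{(F)}. If a line $l$ is not of the form $y=a(\e)x+b(\e)$, then $\HH^1(l\cap E(b))=0$.
\end{theorem}

\begin{proof}
For vertical lines this is immediate from (F). Let $l$ have slope $a_0$. The segments of the family with slope $a_0$ miss $l$. For $\gamma>0$, let $A_\gamma$ be the set of $\e$ with $|a(\e)-a_0|\ge\gamma$ whose segment meets $l$, and let $x(\e)$ be the abscissa of the intersection. It suffices to show that $x(A_\gamma)$ is null.

Fix $\eta>0$. For each $\e\in A_\gamma$, use (F) to choose a cylinder $J\ni\e$ with $\osc_JY_{x(\e)}\le\eta|J|$. For $\e'\in J\cap A_\gamma$,
\[
\gamma\,|x(\e')-x(\e)|\le|Y_{x(\e)}(\e')-Y_{x(\e)}(\e)|\le\eta|J|.
\]
The maximal cylinders among those chosen are disjoint and cover $A_\gamma$. So $x(A_\gamma)$ has outer measure at most $2\eta/\gamma$. Let $\eta\to0$.
\end{proof}

The map $a:\Sigma\to[0,1]$ has two preimages at each dyadic rational in $(0,1)$ and one at every other point. Applying Theorem \ref{thm:min} to the rotations of $E(b)$ by $0^\circ$, $45^\circ$, $90^\circ$ and $135^\circ$ proves Theorem D.

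\end{document}
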